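\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\F{\mathbf{F}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\a{\mathfrak{a}}
\def\B{\mathcal{B}}
\def\A{\mathcal{A}}
\def\J{\mathcal{J}}
\def\si{\sigma}
\def\bb{\backslash}
\def\Cb{\overline{C}}

\newenvironment{res}
  {\begin{equation}\begin{minipage}{0.85\textwidth}}
  {\end{minipage}\end{equation}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[Howe's conjecture for symmetric spaces]{Howe's conjecture for reductive $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_1$, $H_2$ be the fixed point groups of two rational involutions of a
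reductive group $G$ over a non archimedean local field of characteristic not 2.
Fix a compact subset $\Omega$ of $H_1\bb G$ and a compact open subgroup $K$ of $G$.
We prove that the $H_2$-invariant distributions supported in the closure of
$\Omega H_2$ have a finite dimensional space of restrictions to the $K$-invariant
test functions. This is Howe's conjecture for symmetric spaces. It was known in
the group case and on the tangent space.

The proof gives a decomposition of the $H_2$-coinvariants along Newton strata,
with finite dimensional terms in each depth. It follows that the spherical
characters of bounded depth span a finite dimensional space on each stratum.
On distant strata we compute them from the constant terms of $H$-forms.

We also show that Howe's finiteness fails for the triple product space, which is
spherical and wavefront.
\end{abstract}

\maketitle

\section{Introduction}

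\noindent Throughout, $\F$ is a non archimedean local field with
$\mathrm{char}\,\F\neq2$. Its residual characteristic $p$ is arbitrary.

We are given the group $G$ of $\F$-points of a connected reductive $\F$-group and
two involutions $\si_1$, $\si_2$ of it, defined over $\F$. They may be equal, and
they need not commute. For $i=1,2$, let $H_i$ be an open subgroup of finite index
of the fixed point group $G^{\si_i}$ and let $\chi_i$ be a smooth complex
character of $H_i$. Put $X_i=H_i\bb G$. Let $C_i$ be the space of smooth functions
$f:G\to\C$, compactly supported modulo $H_i$, such that
$$f(hg)=\chi_i(h)f(g),\qquad h\in H_i,\ g\in G.$$
The group $G$ acts on $C_i$ by the right regular representation $\rho$. We
abbreviate $X=X_1$ and $C=C_1$. An \emph{invariant distribution} is a linear form
$T$ on $C$ with
$$T(\rho(h)f)=\chi_2(h)^{-1}T(f),\qquad h\in H_2,\ f\in C.$$
Orbital integrals and spherical characters, the local terms of the relative trace
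formula, are examples. If $Z\subset X$ is closed and $H_2$-stable, $\J(Z)$ denotes
the space of invariant distributions supported in $Z$.

Take $G=G'\times G'$, with both involutions exchanging the factors and with trivial
characters. Then $X=G'$ and $H_2$ acts by conjugation. In this case Howe [Ho]
conjectured that, for $\Omega\subset G'$ compact, the restriction of
$\J(\overline{\Omega H_2})$ to the Hecke algebra of a compact open subgroup is
finite dimensional. Clozel [Cl] proved it in characteristic zero by a spectral
method. Barbasch and Moy [BM] gave a proof based on the building. He [He] deduced
it, together with its twisted version, from his Newton decomposition of the
cocenter. The statement on the Lie algebra, due to Howe and Harish-Chandra (cf.\
[HC]), is older and does not suffice for the group.

For a general symmetric space, Rader and Rallis [RR] proved the infinitesimal
statement, on the tangent space, in characteristic zero. H.~Li [Li] obtained a
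version for weighted orbital integrals on the tangent space of the Guo--Jacquet
spaces. As far as we know, the statement on $X$ itself has remained open outside
the group case and its twists. We prove it in general (cf.\ Theorem \ref{howe}).

\smallskip\noindent{\bf Theorem 1.} {\em Let $\Omega$ be a compact subset of $X$
and let $K$ be a compact open subgroup of $G$. The restrictions to $C^K$ of the
elements of $\J(\overline{\Omega H_2})$ form a finite dimensional space.}
\smallskip

This comes from a more precise result. Let $\B$ be the reduced building of $G$ and
let $G_{y,r+}$, for $y\in\B$ and $r\geq0$, be the Moy--Prasad subgroups. A point
$Hg$ of a symmetric space defines the involution $g^{-1}\si g$ of $\B$. Thus a
pair of points of $X_1\times X_2$ defines an action of the infinite dihedral group
on $\B$. The translation vector $\nu$ of this action, together with a central
invariant $\kappa$, gives a partition of $X$ into open $H_2$-stable sets $X(N)$,
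$N=(\nu,\kappa)$. We call them the \emph{Newton strata}.

The space $\Cb$ of coinvariants, whose dual is the space of invariant
distributions, splits accordingly as $\bigoplus_N\Cb(N)$. Let $\Cb_r$ be the image
in $\Cb$ of $\sum_{y\in \B}C^{G_{y,r+}}$. The number $r_0\geq0$ below is defined in
Proposition \ref{r0}. One may take $r_0=0$ if $p$ is odd, $H_i=G^{\si_i}$ and
$\chi_i=1$. One has the following (cf.\ Theorem \ref{newton}).

\smallskip\noindent{\bf Theorem 2.} {\em For $r\geq r_0$,
$$\Cb_r=\bigoplus_N\ \Cb_r\cap\Cb(N),$$
and every term of this sum is finite dimensional.}
\smallskip

Each term is spanned by explicit elements, the images of the \emph{minimal cells}
of Definition \ref{cell}. This leads to a result on spherical characters, valid on
all test functions and not only on those of a given level (cf.\ Theorems
\ref{depth} and \ref{const}).

\smallskip\noindent{\bf Theorem 3.} {\em Let $r\geq r_0$.\\
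(i) The restrictions to $X(N)$ of the spherical characters of all the irreducible
representations of depth at most $r$ span a finite dimensional space of
distributions.\\
(ii) Assume that the $\chi_i$ are trivial and the $H_i$ are algebraic. There is
$c>0$, depending only on $r$, with the following property. If $\alpha(\nu)\geq c$
for some simple root $\alpha$, such a restriction is determined by the constant
terms of the two invariant forms along proper parabolic subgroups. It vanishes if
one of the two forms is cuspidal.}
\smallskip

\noindent{\bf Remark.}\\
(a) Twisted conjugation by an automorphism $\tau$ of $G'$ is obtained by taking
$\si_2(g,g')=(\tau(g'),\tau^{-1}(g))$. So Theorem 1 contains the earlier results on
groups, for complex coefficients and $\mathrm{char}\,\F\neq2$.\\
(b) Theorem 1 implies that germ expansions of orbital integrals hold on
neighborhoods which depend only on the level of the test function (cf.\ Corollary
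\ref{germ}).\\
(c) Theorem 1 does not extend to spherical spaces. It fails for the diagonal
$SL(2)$ in $SL(2)^3$ (cf.\ Section \ref{triple}).
\smallskip

Our method has parallels in the work of Carmona and Delorme [CD] on the constant term of
$H$-forms. They compute with an $H$-form through its averages under compact open
subgroups $J$ with a factorization $J=(J\cap H)(J\cap P)$, a device which goes back
to Kato--Takano [KT] and Lagier [L]. They combine this with two facts. The
directions in which a family of $H$-forms can vary are antiinvariant under $\si$,
and this forces a parabolic subgroup to be a $\si$-parabolic subgroup ([CD], Lemma
5.1). Also, a root vector $Z$ which is negative on an antiinvariant direction is
absorbed by $H$ and $P$, because $Z=(Z+\si Z)-\si Z$ ([CD], proof of Lemma 5.4). We
prove similar statements for points of the building, and we apply
them to the two involutions in turn. Write $K_y=G_{y,r+}$.

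\smallskip\noindent{\bf First key lemma} (cf.\ Lemma \ref{key1}).
{\em Let $x\in X_i$ have stabilizer $H_x$ and involution $\theta_x$. If $y$ lies
between $o\in\B$ and the midpoint of $[o,\theta_xo]$, then $K_y\subset H_xK_o$.}

\smallskip\noindent{\bf Second key lemma} (cf.\ Lemma \ref{key2}).
{\em Let $\theta_1,\theta_2$ be involutive isometries of $\B$. When $y$ moves from
$o$ towards $\theta_1o\neq o$, the function
$\varphi(y)=d(y,\theta_1y)+d(y,\theta_2y)$ decreases strictly, unless $y$ moves
along a line which is reversed by both involutions. In the latter case $o$
minimizes $\varphi$.}
\smallskip

The two lemmas are used as follows. An element of $\Cb_r$ is represented by
tensors $f_1\otimes f_2\in C_1^{K_o}\otimes C_2^{K_o}$, modulo the diagonal action
of $G$. Cut the $f_i$ into small pieces. By the first lemma, $f_1$ is invariant
under $K_y$ for some $y$ closer to the fixed points of $\theta_1$. Hence $f_2$ may
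be replaced by its $K_y$-average, and the tensor is now located at $y$. By the
second lemma this lowers $\varphi$, unless $\varphi$ was minimal. In the minimal
case the tensor is supported in a single Newton stratum, and a given stratum
carries only a finite dimensional space of such tensors.

Descent along a displacement function on the building appears, in the group case,
in [BM] and in DeBacker's work [DB]. The statement of Theorem 2 is modelled on
[He], which rests on the theorem of He and Nie [HN] on elements of minimal length.
We do not use that theorem. The first key lemma is an exact form of the wavefront
lemma of Eskin and McMullen [EM] (cf.\ also [SV], Section 5.3).

\section{Notation}

\subsection{The building}
The valuation of $\F$ has value group $\Z$, and $\varpi$ is a uniformizer. Let
$A_G$ be the maximal split torus of the center of $G$. Put
$\a_G=X_*(A_G)\otimes\R$ and let $H_G:G\to\a_G$ be the Harish-Chandra
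homomorphism. It is trivial on compact subgroups, and it maps $A_G$ properly onto a
lattice.

We fix a maximal split torus $A$ of $G$ and a minimal parabolic subgroup
containing it. The apartment $\A\subset\B$ of $A$ is an affine space under
$\a=(X_*(A)\otimes\R)/\a_G$. Let $\a^+$ be the closed positive chamber. We use the
norm $\Vert v\Vert^2=\sum_\alpha\alpha(v)^2$, the sum running over the roots of
$A$, and the corresponding distance $d$ on $\B$. Every $\F$-automorphism $\tau$ of
$G$ acts on $\B$ by an isometry, with $\tau(gy)=\tau(g)\tau(y)$. We refer to [KP]
for the following facts.
\begin{res}\label{build}
$\B$ is a complete, locally compact CAT(0) space. Every geodesic segment or line
lies in an apartment. The torus $A_G$ acts trivially on $\B$, and $G$ acts properly
on $\B\times\a_G$. A $G$-orbit in $\B$ has finitely many points in each bounded
set. There is a compact set $D\subset\A$ with $GD=\B$.
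\end{res}
The vectorial distance $\vec d:\B\times\B\to\a^+$ is $G$-invariant and has norm
$d$. It is additive along geodesics and $1$-Lipschitz in each variable.

If $J$ is a compact open subgroup of $G$, then $e_J$ denotes averaging over $J$, on
vectors as well as on linear forms.

\subsection{Filtration subgroups}
We use the groups $G_{y,r}$ and $G_{y,r+}=\bigcup_{s>r}G_{y,s}$, for $y\in\B$ and
$r\geq0$ (cf.\ [MP], [KP], and [MS], Section 5). They are compact, open, and normal
in the stabilizer of $y$, and they form a basis of neighborhoods of $1$. The groups
$G_{y,r+}$ are pro-$p$. One has $\tau(G_{y,r})=G_{\tau y,r}$ for every
$\F$-automorphism $\tau$, inner or not.

For $y\in\A$ and $r>0$, the group $G_{y,r}$ is the product, in any order and with
uniqueness, of subgroups of the centralizer of $A$ and of the root groups. The
first factor does not depend on $y$. The factor attached to a reduced root $\alpha$
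is generated by the affine root groups $U_\psi$ such that the gradient of $\psi$ is
a positive multiple of $\alpha$ and $\psi(y)\geq r$. The same holds for
$G_{y,r+}$, $r\geq0$, with strict inequalities. The jumps of all these filtrations
are discrete. We record two consequences.
\begin{res}\label{semi}
If $(y,s)\in\B\times\R_{\geq0}$ is close enough to $(o,r)$, then
$G_{o,r+}\subset G_{y,s+}$ and $G_{y,s}\subset G_{o,r}$. In particular $G_{o,0+}$
fixes a neighborhood of $o$ pointwise.
\end{res}
\begin{res}\label{segm}
Let $z\in[y,y']$. For $r\geq0$ one has $G_{y,r+}\cap G_{y',r+}\subset G_{z,r+}$ and
$$G_{z,r+}=(G_{z,r+}\cap G_{y',r+})\,(G_{z,r+}\cap G_{y,r+}).$$
If $z\neq y$ and $s>0$, one has
$$G_{z,s}=(G_{z,s}\cap G_{y',s})\,(G_{z,s}\cap G_{y,s+}).$$
\end{res}
To obtain the two products, take an apartment containing $y$ and $y'$. Put in the
first factor the centralizer of the torus and the roots with $\alpha(y'-y)\geq0$,
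and put the other roots in the second factor.

\subsection{Symmetric spaces}
In this subsection $(\si,H,\chi)$ is one of the two triples $(\si_i,H_i,\chi_i)$.
For $x=Hg$ we set
$$\theta_x=\mathrm{Int}(g)^{-1}\circ\si\circ\mathrm{Int}(g),\qquad
H_x^0=g^{-1}(\ker\chi)g,\qquad d_x(y)=d(y,\theta_xy).$$
These do not depend on the choice of $g$. The function $d_x$ is $2$-Lipschitz on
$\B$, and
\begin{equation}\label{equiv}
\theta_{xg}\,y=g^{-1}\theta_x(gy),\qquad d_{xg}(y)=d_x(gy),\qquad g\in G,\ y\in\B.
\end{equation}

\begin{lem}\label{proper}
Let $R\geq0$ and let $\mathfrak b\subset\a_G$ be bounded. The points $x=Hg$ such
that $H_G(g)\in\mathfrak b$ and $d_x(y)\leq R$ for some $y\in D$ form a relatively
compact subset of $H\bb G$.
\end{lem}
\begin{proof}
Put $s(g)=g^{-1}\si(g)$. By [Ri], Lemma 2.4, $s$ identifies the algebraic quotient
of $G$ by $G^\si$ with a closed subvariety of $G$. Since $G^\si$ is smooth, the
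$G$-orbits in the set of $\F$-points of this subvariety are open, hence closed. So
$s$ induces a proper map $H\bb G\to G$. For the points under consideration,
$H_G(s(g))$ is bounded and $s(g)\si(y)=\theta_xy$ is within distance $R$ of $D$. By
(\ref{build}), $s(g)$ stays in a compact set.
\end{proof}

\begin{prop}\label{r0}
There is $r_0\geq0$ such that the following holds for both triples, for all
$r\geq r_0$ and for all $y\in\B$.\\
(i) $G^\si\cap G_{y,r+}\subset\ker\chi$.\\
(ii) Let $\theta=\theta_x$ with $x\in H\bb G$. Let $c=a^{-1}b^{-1}ab$ with
$a\in G_{y,r+}$ and $b\in G_{y,r}$. If $\theta(c)=c^{-1}$, there is
$k\in G_{y,r+}$ such that $k^2=c$ and $\theta(k)=k^{-1}$.\\
If $p$ is odd, (ii) holds for all $r\geq0$.
\end{prop}
\begin{proof}
(i) By (\ref{segm}), $G^\si\cap G_{y,r+}$ is contained in $G_{m,r+}$, where $m$ is
the midpoint of $[y,\si y]$. This point is fixed by $\si$. Write $m=gz$ with
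$z\in D$. Multiplying $g$ by an element of $A_G$, we may assume that $H_G(g)$ lies
in a fixed bounded set. As $d_{Hg}(z)=0$, Lemma \ref{proper} shows that $m\in HD'$,
where $D'$ is a fixed compact subset of $\B$. The group $\ker\chi$ is normal in $H$
and open in $G^\si$. So it is enough to know that, as $r\to\infty$, the groups
$G_{z,r+}$ shrink to $1$ uniformly in $z\in D'$. This follows from (\ref{semi}).

(ii) Since $b$ normalizes $G_{y,r+}$, the element $c$ lies in this pro-$p$ group.
If $p$ is odd, $c$ has a square root $k$ in the closed subgroup that it generates,
and $\theta$ acts on that subgroup by inversion. For $p=2$, see Section
\ref{dyadic}.
\end{proof}

\subsection{Coinvariants}
Let $\Cb$ be the quotient of $C$ by the span of the functions
$\rho(h)f-\chi_2(h)^{-1}f$, $h\in H_2$, and let $[f]$ be the class of $f$. The
invariant distributions are the linear forms on $\Cb$.

The groups $G$ and $H_i$ are unimodular. We fix invariant measures on the $X_i$ and
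we define
\begin{equation}\label{I}
I:C_1\otimes C_2\to\Cb,\qquad
I(f_1\otimes f_2)=\int_{H_2\bb G}f_2(g)\,[\rho(g)f_1]\,dg.
\end{equation}
The integral is a finite sum. The map $I$ is invariant under the diagonal action of
$G$. Hence, for every compact open subgroup $J$,
\begin{equation}\label{adj}
I(e_Jf_1\otimes f_2)=I(f_1\otimes e_Jf_2)=I(e_Jf_1\otimes e_Jf_2).
\end{equation}
Let $r\geq r_0$ and $J=G_{y,r+}$. By Proposition \ref{r0} (i), there is a function
$f_J\in C_2^J$, supported on $H_2J$, with $f_J(1)=1$. Then
\begin{equation}\label{unit}
I(f\otimes f_J)=\mathrm{vol}(H_2\bb H_2J)\,[f],\qquad f\in C^J.
\end{equation}

\section{Two key lemmas and the Newton map}

In this section and the next one we fix $r\geq r_0$, and we write $K_y=G_{y,r+}$
and $e_y=e_{K_y}$.

\subsection{Absorption along an antiinvariant direction}

\begin{lem}\label{key1}
Let $x\in X_i$ and $o\in\B$. Let $m$ be the midpoint of $[o,\theta_xo]$. Then
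$$K_y\subset H_x^0K_o,\qquad y\in[o,m].$$
\end{lem}
\begin{proof}
Put $\theta=\theta_x$. Assume first that $y$ is so close to $o$ that
$K_o\subset K_y\subset G_{o,r}$ (cf.\ (\ref{semi})). By (\ref{segm}),
$K_y=(K_y\cap K_{\theta o})(K_y\cap K_o)$. So it suffices to treat an element $u$ of
$K_y\cap K_{\theta o}$. Then $a:=\theta(u)$ belongs to $K_o$. Put
$$c=(ua)^{-1}\theta(ua)=a^{-1}u^{-1}au.$$
The first expression shows that $\theta(c)=c^{-1}$. By Proposition \ref{r0} (ii),
$c=k^2$ with $k\in K_o$ and $\theta(k)=k^{-1}$. The element $h=uak$ satisfies
$$\theta(h)=ua\,c\,k^{-1}=h.$$
Moreover $h\in uK_o\subset K_y$. If $x=H_ig$, this gives
$ghg^{-1}\in G^{\si_i}\cap K_{gy}$, so that $h\in H_x^0$ by Proposition \ref{r0}
(i). Therefore $u\in H_x^0K_o$.

In general, parametrize $[o,m]$ by arc length, $t\mapsto y_t$. Let $t_0$ be the
supremum of the $t$ such that the inclusion holds on $[o,y_t]$. It holds at
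$y_{t_0}$, because $K_{y_{t_0}}\subset K_{y_t}$ for $t$ close to $t_0$. Suppose that
$y_{t_0}\neq m$. Since $\theta$ reverses $[o,\theta o]$, the point $m$ is also the
midpoint of $[y_{t_0},\theta y_{t_0}]$. By the first part of the proof,
$K_{y_t}\subset H_x^0K_{y_{t_0}}\subset H_x^0K_o$ for $t$ slightly larger than
$t_0$. This contradicts the definition of $t_0$.
\end{proof}

\subsection{Directions which are antiinvariant for both involutions}

\begin{lem}\label{key2}
Let $\theta_1$, $\theta_2$ be involutive isometries of $\B$ and put
$\varphi(y)=d(y,\theta_1y)+d(y,\theta_2y)$. Let $o\in\B$ and let $m_i$ be the
midpoint of $[o,\theta_io]$. Assume that $m_1\neq o$, and let $y\in[o,m_1]$,
$y\neq o$.\\
(i) One has $\varphi(y)\leq\varphi(o)$.\\
(ii) If equality holds, then $o\in[m_1,m_2]$, and this segment lies on a line $L$
on which $\theta_i$ acts as the reflection in $m_i$, for $i=1,2$. Moreover $o$
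minimizes $\varphi$ on $\B$.\\
The same is true with the indices exchanged.
\end{lem}
\begin{proof}
(i) Let $t=d(o,y)$. As $\theta_1$ reverses $[o,\theta_1o]$, one has
$d(y,\theta_1y)=d(o,\theta_1o)-2t$. The triangle inequality gives
$$d(y,\theta_2y)\leq t+d(o,\theta_2o)+t.$$

(ii) Equality means that the broken path $y,o,\theta_2o,\theta_2y$ is a geodesic.
In a CAT(0) space a local geodesic is a geodesic ([BH], II.1.4). Hence
$S=[m_1,o]\cup[o,m_2]$ is a geodesic segment, of length $\varphi(o)/2$. The path
$S\cup\theta_1S$ is geodesic near $m_1$, since it contains $[o,\theta_1o]$. The
path $S\cup\theta_2S$ is geodesic near $m_2$, since it contains $[y,\theta_2y]$.
So the successive images of $S$ under the group generated by $\theta_1$ and
$\theta_2$ form a local geodesic, hence a line $L$.

The isometry $\gamma=\theta_1\theta_2$ translates $L$ by $\varphi(o)$. For every
$z\in\B$ and $n\geq1$ one gets
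$n\,d(z,\gamma z)\geq d(z,\gamma^nz)\geq n\varphi(o)-2d(z,o)$. Thus
$d(z,\gamma z)\geq\varphi(o)$. Finally
$$\varphi(z)\geq d(\theta_2z,\theta_1z)=d(\theta_2z,\gamma\theta_2z)\geq\varphi(o).
\qedhere$$
\end{proof}

\subsection{The Newton map}
For a pair $\mathbf x=(x_1,x_2)=(H_1g_1,H_2g_2)$ in $X_1\times X_2$ we set
$$\varphi_{\mathbf x}=d_{x_1}+d_{x_2},\qquad
\gamma_{\mathbf x}=\theta_{x_1}\theta_{x_2}.$$
Let $\kappa(\mathbf x)$ be the class of $H_G(g_1)-H_G(g_2)$ in
$\a_G/(\a_G^{\si_1}+\a_G^{\si_2})$. It is well defined, because
$H_G(H_i)\subset\a_G^{\si_i}$. The point $\theta_{x_i}o$ lies in the $G$-orbit of
$\si_io$. So (\ref{build}) implies:
\begin{res}\label{discrete}
For $o$ fixed and $\mathbf x$ varying, $\varphi_{\mathbf x}(o)$ takes only finitely
many values in each bounded interval.
\end{res}

\begin{prop}\label{nu}
Let $\mathbf x=(x_1,x_2)\in X_1\times X_2$.\\
(i) The function $\varphi_{\mathbf x}$ attains its minimum.\\
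(ii) The limit $\nu(\mathbf x)=\lim_n\frac1n\vec d(y,\gamma_{\mathbf x}^ny)$ exists
and does not depend on $y\in\B$. If $o$ minimizes $\varphi_{\mathbf x}$, then
$$\nu(\mathbf x)=\vec d(\theta_{x_2}o,o)+\vec d(o,\theta_{x_1}o),\qquad
\Vert\nu(\mathbf x)\Vert=\varphi_{\mathbf x}(o).$$
(iii) Let $o\in\B$ and $\mathbf x'=(x_1k_1,x_2k_2)$ with $k_1,k_2\in G_{o,0+}$. Then
$\varphi_{\mathbf x'}=\varphi_{\mathbf x}$ near $o$. If $o$ minimizes
$\varphi_{\mathbf x}$, then it minimizes $\varphi_{\mathbf x'}$, and one has
$\nu(\mathbf x')=\nu(\mathbf x)$ and $\kappa(\mathbf x')=\kappa(\mathbf x)$.
\end{prop}
\begin{proof}
(i) Write a minimizing sequence as $g_nz_n$ with $z_n\in D$. We may assume that
$z_n$ tends to some $z$. As $\varphi_{\mathbf x}$ is Lipschitz, $g_nz$ is also a
minimizing sequence. Now
$\varphi_{\mathbf x}(g_nz)=\varphi_{\mathbf xg_n}(z)$, and (\ref{discrete}) applies.

(ii) Changing $y$ changes $\vec d(y,\gamma_{\mathbf x}^ny)$ by a bounded amount, so
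we may choose $y$. If $\varphi_{\mathbf x}(o)=0$, we take $y=o$. Otherwise Lemma
\ref{key2} (ii) applies, for one of the two indices. We take
$y=\theta_{x_2}o\in L$, so that $\gamma_{\mathbf x}y=\theta_{x_1}o$, and we use the
additivity of $\vec d$ along $L$.

(iii) The first claim follows from (\ref{equiv}) and (\ref{semi}). If $o$ does not
minimize $\varphi_{\mathbf x'}$, Lemma \ref{key2} gives points arbitrarily close to
$o$ where $\varphi_{\mathbf x'}$ is smaller. This proves the second claim. One has
$\theta_{x_ik_i}o=k_i^{-1}\theta_{x_i}o$ and $k_io=o$, so (ii) gives the equality
for $\nu$. The equality for $\kappa$ is clear.
\end{proof}

\begin{defi}
The \emph{Newton map} is $\mathbf x\mapsto N(\mathbf x)=(\nu(\mathbf x),\kappa(\mathbf x))$.
For a value $N$ of this map, $X(N)$ is the set of $x\in X$ such that the pair formed
by $x$ and the base point of $X_2$ has image $N$.
\end{defi}

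The Newton map is invariant under the diagonal action of $G$. By Proposition
\ref{nu} (i) and (iii) it is locally constant. So the sets $X(N)$ are open, closed
and $H_2$-stable, and a compact subset of $X$ meets finitely many of them. Let
$\Cb(N)$ be the image in $\Cb$ of the functions supported in $X(N)$. Then
$$\Cb=\bigoplus_N\Cb(N).$$
We call a subspace of $\Cb$ \emph{graded} if it is the sum of its intersections
with the $\Cb(N)$. From (\ref{I}) and the invariance of the Newton map one gets:
\begin{res}\label{supp}
If the Newton map is equal to $N$ on the support of $f_1\otimes f_2$, then
$I(f_1\otimes f_2)\in\Cb(N)$.
\end{res}

\section{Reduction to minimal cells}

\begin{defi}\label{cell}
A $G$-submodule $W$ of $C$ is \emph{local of level $r$} if, for every $o\in\B$, the
space $W^{K_o}$ is stable under multiplication by the characteristic functions of
the $G_{o,0+}$-orbits in $X$. We then put $W_r=\sum_oW^{K_o}$.

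A \emph{cell} for $W$, located at $o$, is a nonzero tensor $f_1\otimes f_2$ with
$f_1\in W^{K_o}$ and $f_2\in C_2^{K_o}$, each $f_i$ being supported in a single
$G_{o,0+}$-orbit. Let $\mathbf x$ be a point of its support. The \emph{length} of
the cell is $\varphi_{\mathbf x}(o)$. The cell is \emph{minimal} if $o$ minimizes
$\varphi_{\mathbf x}$, and its \emph{type} is then $N(\mathbf x)$.
\end{defi}

By Proposition \ref{nu} (iii), these notions do not depend on $\mathbf x$. The
module $C$ itself is local. Every element of $W^{K_o}\otimes C_2^{K_o}$ is a sum of
cells located at $o$. The translate by $\rho(g)\otimes\rho(g)$ of a cell located at
$o$ is a cell located at $go$. It has the same length and the same image under $I$,
and minimality and type are preserved. We fix a local submodule $W$.

\begin{lem}\label{descent}
The image under $I$ of a cell which is not minimal is a sum of images of cells of
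strictly smaller length.
\end{lem}
\begin{proof}
Let $f_1\otimes f_2$ be such a cell, located at $o$. Let $\mathbf x=(x_1,x_2)$ be in
its support and put $O_l=x_lG_{o,0+}$ for $l=1,2$. Since
$\varphi_{\mathbf x}(o)>0$, there is an index $i$ with $\theta_{x_i}o\neq o$. Choose
$y\neq o$ in the first half of $[o,\theta_{x_i}o]$, close enough to $o$ to be fixed
by $G_{o,0+}$. By Lemma \ref{key2},
\begin{equation}\label{drop}
\varphi_{\mathbf x}(y)<\varphi_{\mathbf x}(o).
\end{equation}

We claim that $f_i$ is invariant under $K_y$. Let $x=x_ik$ with $k\in G_{o,0+}$.
Then $[o,\theta_xo]=k^{-1}[o,\theta_{x_i}o]$, and $k$ fixes $y$. So $y$ lies in the
first half of $[o,\theta_xo]$, and Lemma \ref{key1} gives $K_y\subset H_x^0K_o$.
This holds for all $x\in O_i$. It follows that $O_i$, and hence its complement, is
stable under $K_y$. It also follows that $f_i(gk')=f_i(g)$ if $H_ig\in O_i$ and
$k'\in K_y$. The claim is proved.

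From (\ref{adj}) we now obtain
$$I(f_1\otimes f_2)=I(e_yf_1\otimes e_yf_2).$$
The function $e_yf_l$ is supported in $x_lG_{o,0+}K_y$. Both groups fix $y$, so
$d_x(y)=d_{x_l}(y)$ for every $x$ in this set. As $e_yf_1\in W^{K_y}$, the tensor
$e_yf_1\otimes e_yf_2$ is a sum of cells located at $y$, all of length
$\varphi_{\mathbf x}(y)$. We conclude by (\ref{drop}).
\end{proof}

\begin{prop}\label{span}
The image of $W_r$ in $\Cb$ is spanned by the images of the minimal cells for $W$.
In particular it is graded.
\end{prop}
\begin{proof}
As $W_r$ is stable under $G$, the image of a cell lies in the image of $W_r$.
Conversely, by (\ref{unit}), the image of $W_r$ is spanned by images of cells. Call
a cell \emph{bad} if its image is not in the span of the images of the minimal
cells. Suppose that bad cells exist, and let $t$ be the infimum of their lengths.

We first show that $t$ is attained. Choose bad cells whose lengths $t_n$ tend to
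$t$. After translation they are located at points $o_n\in D$, and we may assume
that $o_n$ tends to some $o$. For $n$ large, $K_o\subset K_{o_n}$ by (\ref{semi}).
So the $n$-th cell is a sum of cells located at $o$, whose lengths are at most
$t_n+4d(o,o_n)$. One of these is bad. By (\ref{discrete}), its length is at most
$t$ when $n$ is large.

A bad cell of length $t$ is not minimal. By Lemma \ref{descent} there is a bad cell
of smaller length, which is absurd. The last assertion follows from (\ref{supp})
and Proposition \ref{nu} (iii).
\end{proof}

\begin{lem}\label{finite}
The images of the minimal cells of a given type $N=(\nu,\kappa)$ span a finite
dimensional subspace of $\Cb(N)$.
\end{lem}
\begin{proof}
In this proof, ``fixed'' means depending only on $N$ and $r$. We may assume that
the cell is located at a point $o\in D$. By (\ref{semi}) and the compactness of $D$,
$K_o$ contains a fixed open subgroup $J$, and $G_{o,0+}$ lies in a fixed compact
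set.

Let $(H_1g_1,H_2g_2)$ be in the support of the cell. Choose $z_i\in A_G$ such that
$H_G(g_iz_i)$ lies in a fixed bounded set. The length of the cell is
$\Vert\nu\Vert$. By Lemma \ref{proper}, $H_ig_iz_i$ lies in a fixed compact subset
of $X_i$.

Since $\kappa$ is given, $H_G(z_1^{-1}z_2)$ is within a fixed distance of
$\a_G^{\si_1}+\a_G^{\si_2}$. The group $H_G(A_G\cap H_i)$ is a lattice of full rank
in $\a_G^{\si_i}$. Hence
$$z_1^{-1}z_2=w\,y_1y_2,\qquad y_i\in A_G\cap H_i,$$
where $w$ lies in a fixed compact subset of $A_G$. Put
$z=z_1y_1=z_2w^{-1}y_2^{-1}$. Then
$$H_1g_1z=H_1g_1z_1,\qquad H_2g_2z=H_2g_2z_2w^{-1}.$$
So the translate of the cell by the central element $z^{-1}$ is supported in a
fixed compact subset of $X_1\times X_2$. It is invariant under $J\times J$. Such
functions form a finite dimensional space.
\end{proof}

\section{Main theorems}

\subsection{Newton decomposition and Howe's conjecture}
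Put $C_r=\sum_{y}C^{G_{y,r+}}$. Let $\Cb_r$ be its image in $\Cb$, and put
$\Cb_r(N)=\Cb_r\cap\Cb(N)$.

\begin{theo}\label{newton}
Let $r\geq r_0$. Then $\Cb_r=\bigoplus_N\Cb_r(N)$. The space $\Cb_r(N)$ is spanned
by the images of the minimal cells of type $N$, and it is finite dimensional.
\end{theo}
\begin{proof}
Apply Proposition \ref{span} and Lemma \ref{finite} with $W=C$.
\end{proof}

\begin{theo}\label{howe}
Let $\Omega\subset X$ be compact and let $r\geq r_0$. The restrictions to $C_r$ of
the elements of $\J(\overline{\Omega H_2})$ form a space of dimension at most
$$\sum_{N:\ X(N)\cap\Omega\neq\emptyset}\dim\Cb_r(N)<\infty.$$
In particular, for every compact open subgroup $K$, their restrictions to $C^K$
form a finite dimensional space.
\end{theo}
\begin{proof}
Finitely many strata meet $\Omega$. Their union is closed and $H_2$-stable, so it
contains $\overline{\Omega H_2}$. An element $T$ of $\J(\overline{\Omega H_2})$
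therefore vanishes on $\Cb(N)$ for all the other $N$. By Theorem \ref{newton}, the
restriction of $T$ to $C_r$ is determined by its values on the $\Cb_r(N)$ which
occur in the sum. Finally $C^K\subset C_r$ for $r$ large.
\end{proof}

\begin{cor}\label{germ}
Let $(Z_n)$ be a decreasing sequence of closed $H_2$-stable subsets of
$\overline{\Omega H_2}$, with intersection $Z$. Let $r\geq r_0$. For $n$ large,
$\J(Z_n)$ and $\J(Z)$ have the same space of restrictions to $C_r$.
\end{cor}
\begin{proof}
By Theorem \ref{howe}, the spaces of restrictions of the $\J(Z_n)$ stabilize to a
finite dimensional space $E$. It contains the restrictions of $\J(Z)$. So it
suffices to show that a function $f\in C_r$ which is killed by $\J(Z)$ is killed by
$E$. The restriction of $f$ to $Z$ is zero in the coinvariants of the functions on
$Z$. Hence $[f]=[f']$, where $f'\in C$ vanishes on $Z$. The support of $f'$ is
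compact, so it is disjoint from $Z_n$ for $n$ large.
\end{proof}

For instance, let $Z$ be the fiber of a point under the map from $X$ to the
invariant theoretic quotient, intersected with a Newton stratum. The corollary
expresses every orbital integral near $Z$ through finitely many distributions
supported on $Z$, simultaneously for all $f\in C_r$.

\subsection{Distributions of bounded depth}
For $s>0$ write $e_{y,s}$ for $e_{G_{y,s}}$. Define two $G$-submodules of $C$ by
\begin{align*}
C^{\geq s}&=\{f\in C\mid e_{y,s}f=0\ \text{for all}\ y\in\B\},\\
C^{>r}&=\{f\in C\mid e_{G_{y,r+}}f=0\ \text{for all}\ y\in\B\}.
\end{align*}
Every smooth representation is the direct sum of its parts of depth $\leq r$ and of
depth $>r$ (cf.\ [MP], [BKV]). Here this reads
\begin{equation}\label{split}
C=C_r\oplus C^{>r}.
\end{equation}
We say that an invariant distribution has \emph{depth at most $r$} if it vanishes
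on $C^{>r}$.

A \emph{spherical character} of an irreducible smooth representation is an
invariant distribution which factors through a $G$-homomorphism from $C$ onto that
representation. If the representation has depth at most $r$, it has a nonzero
vector fixed by some $G_{y,r+}$. The image of $C^{>r}$ is a subrepresentation
without such vectors, hence is zero. So the spherical character has depth at most
$r$.

\begin{lem}\label{new}
(i) For $s>0$, the submodule $C^{\geq s}$ is local of level $s$.\\
(ii) Put $C^{(s)}=\sum_y(C^{\geq s})^{G_{y,s+}}$. Then $C^{>r}=\sum_{s>r}C^{(s)}$.
\end{lem}
\begin{proof}
(i) Let $o\in\B$. By (\ref{semi}) there is a ball $U$ centered at $o$ such that
$G_{o,s+}\subset G_{z,s}\subset G_{o,s}$ for $z\in U$. Let $f\in C$ be fixed by
$G_{o,s+}$. Given $y\neq o$, choose $z\in U\cap[o,y]$ with $z\neq o$. By the last
formula of (\ref{segm}), $e_{z,s}f$ is the average of $f$ under
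$G_{z,s}\cap G_{y,s}$. Hence $e_{y,s}f=e_{y,s}e_{z,s}f$. Therefore
\begin{equation}\label{loc}
(C^{\geq s})^{G_{o,s+}}=\{f\in C^{G_{o,s+}}\mid e_{z,s}f=0\ \text{for all}\ z\in U\}.
\end{equation}
For $z\in U$ one has $G_{z,s}\subset G_{o,0+}$. So $e_{z,s}$ commutes with
multiplication by $G_{o,0+}$-invariant functions, and (i) follows.

(ii) For $s>r$ one has $G_{y,s}\subset G_{y,r+}$, hence $C^{(s)}\subset C^{>r}$. By
(\ref{split}), it remains to show that $E:=C_r+\sum_{s>r}C^{(s)}$ is equal to $C$.

Suppose not. Let $s$ be the infimum of the $t\geq r$ such that
$C^{G_{y,t+}}\not\subset E$ for some $y$. As $E$ is stable under $G$, we may take
$y\in D$. By (\ref{semi}) and compactness, there is $o\in D$ with
$C^{G_{o,s+}}\not\subset E$. In particular $s>r$.

The space $C^{G_{o,s+}}$ is a representation of the finite group
$G_{o,s}/G_{o,s+}$. It is therefore the sum of the images of the projectors
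$e_{z,s}$, $z\in U$, and of their common kernel. The common kernel lies in $C^{(s)}$
by (\ref{loc}). The images lie in $E$, because $G_{z,s}=G_{z,t+}$ for $t$ slightly
smaller than $s$. This is a contradiction.
\end{proof}

\begin{theo}\label{depth}
Let $r\geq r_0$ and let $T$ be an invariant distribution of depth at most $r$.\\
(i) The product of $T$ by the characteristic function of $X(N)$ has depth at most
$r$. It is determined by the values of $T$ on $\Cb_r(N)$.\\
(ii) The invariant distributions of depth at most $r$ which are supported in $X(N)$
form the dual space of $\Cb_r(N)$. In particular, the restrictions to $X(N)$ of the
spherical characters of depth at most $r$ span a finite dimensional space.
\end{theo}
\begin{proof}
For $s>r$, apply Proposition \ref{span} at level $s$ to $W=C^{\geq s}$. This is
allowed by Lemma \ref{new} (i), and it shows that the image of $C^{(s)}$ in $\Cb$ is
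graded. By Lemma \ref{new} (ii), the image $\Cb^{>r}$ of $C^{>r}$ is graded. By
(\ref{split}) and Theorem \ref{newton},
$$\Cb(N)=\Cb_r(N)\oplus\big(\Cb^{>r}\cap\Cb(N)\big).$$
Both assertions follow.
\end{proof}

\begin{rem}
In the setting of Hakim [Ha] and Rader--Rallis [RR], a spherical character is
locally constant on the regular set and has a germ expansion at the base point. By
Theorem \ref{depth} (ii), the neighborhoods on which these properties hold can be
chosen to depend only on the depth of the representation, and on the point.
\end{rem}

\section{Constant term of spherical characters}

In this section the $\chi_i$ are trivial, and $H_i$ is the group of $\F$-points of
an open algebraic subgroup of the fixed point group of $\si_i$. We fix $r\geq r_0$
and we keep the notation $K_y$, $e_y$.

Let $(\pi,V)$ be an irreducible smooth representation of $G$. Let $(Q,Q^-)$ be a
pair of opposite parabolic subgroups with common Levi subgroup $M$. We denote by
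$j_Q:V\to V_Q$ the projection onto the Jacquet module, and by
$\langle\cdot,\cdot\rangle_Q$ Casselman's pairing between $(\check V)_{Q^-}$ and
$V_Q$. We need two results, both recalled in [CD], Section 3.1. The first is due to
Casselman and Bernstein.
\begin{res}\label{cass}
Let $Q$ be standard and let $J$ be a compact open subgroup. There is
$\varepsilon_J>0$, independent of $V$, such that
$$\langle\check v,\pi(a)v\rangle=\langle j_{Q^-}\check v,\,j_Q(\pi(a)v)\rangle_Q$$
for $v\in V^J$, $\check v\in\check V^J$, and every antidominant $a\in A$ with
$|\alpha(a)|<\varepsilon_J$ for the simple roots $\alpha$ outside $M$.
\end{res}
Let $\theta$ be an involution with $\theta(Q)=Q^-$, so that $Q$ is a
$\theta$-parabolic subgroup. Let $\xi$ be a linear form on $V$ which is invariant
under the corresponding symmetric subgroup. The second result is due to
Kato--Takano [KT] and Lagier [L].
\begin{res}\label{lag}
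There is a linear form $\xi_{Q^-}$ on $V_Q$, the constant term of $\xi$, with the
following property. If $v\in V$, and if $a\in A_M$ is strictly $Q$-antidominant with
$\theta(a)=a^{-1}$, then for $n$ large
$$\langle\xi,\pi(a^n)v\rangle=\langle\xi_{Q^-},\,j_Q(\pi(a^n)v)\rangle.$$
\end{res}
The form $\xi$ is called cuspidal if all its constant terms along proper
$\theta$-parabolic subgroups vanish.

Let $\xi_1$ be an $H_1$-form on $V$ and let $\xi_2$ be an $H_2$-form on $\check V$.
For $x=H_ig$, write $\xi_x$ for the translate of $\xi_i$ by $g^{-1}$. The map
$f\mapsto\int_Xf(x)\xi_x\,dx$ sends $C$ to $\check V$. Composing it with $\xi_2$, we
get a spherical character $T$. Let $f_i$ be the characteristic function of
$x_iK_o$, divided by its volume. Then, by (\ref{I}),
\begin{equation}\label{value}
T(I(f_1\otimes f_2))=\langle e_o\xi_{x_1},e_o\xi_{x_2}\rangle.
\end{equation}
Every minimal cell is a linear combination of minimal cells of this form. If $\pi$
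has depth at most $r$, Theorems \ref{newton} and \ref{depth} show that the numbers
(\ref{value}), for the minimal cells of type $N$, determine $T$ on $X(N)$.

Consider such a minimal cell, with $\nu\neq0$, and put $\theta_i=\theta_{x_i}$.
Lemma \ref{key2} provides a line $L$ and points $m_1,m_2$ on it. After a translation
by $G$, we may assume that $L\subset\A$, that $m_1-m_2=\nu/2\in\a^+$, and that $m_1$
lies in a fixed compact subset of $\A$. For $c>0$, let $Q=Q(\nu,c)$ be the standard
parabolic subgroup whose Levi subgroup $M$ has as simple roots the simple roots
$\alpha$ with $\alpha(\nu)<c$.

\begin{theo}\label{const}
There is $c>0$, depending on $r$ but not on $\pi$, the forms $\xi_i$ or the cell,
such that the following holds.\\
(i) $Q$ is both a $\theta_1$-parabolic and a $\theta_2$-parabolic subgroup, and
$$\langle e_o\xi_{x_1},e_o\xi_{x_2}\rangle=
\big\langle e_{K_{m_1}\cap M}(\xi_{x_1})_{Q^-},\
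e_{K_{m_2}\cap M}(\xi_{x_2})_{Q}\big\rangle_Q.$$
(ii) Assume that $\pi$ has depth at most $r$ and that $\xi_1$ or $\xi_2$ is
cuspidal. Then $T$ vanishes on every stratum such that $\alpha(\nu)\geq c$ for some
simple root $\alpha$.
\end{theo}
In (i), the two averaged constant terms are smooth linear forms on $V_Q$ and on
$(\check V)_{Q^-}$. They are viewed as elements of $(\check V)_{Q^-}$ and of $V_Q$.
\begin{proof}
Let $P$ and $P^-$ be the stabilizers of the ends of $L$ in the directions $\nu$ and
$-\nu$. Each $\theta_i$ exchanges them. So $\theta_i$ preserves the split center of
$P\cap P^-$, and it sends $\nu$ to $-\nu$. Consequently $-\theta_i$ permutes the
simple roots of this torus in $P$, and it preserves their values at $\nu$. Hence
$\theta_i(Q)=Q^-$.

By Lemma \ref{key1}, $e_o\xi_{x_i}=e_oe_{m_i}\xi_{x_i}$. By (\ref{segm}),
$K_o=(K_o\cap K_{m_1})(K_o\cap K_{m_2})$. Put $\check v=e_{m_1}\xi_{x_1}\in\check V$
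and $v=e_{m_2}\xi_{x_2}\in V$. Then
$$\langle e_o\xi_{x_1},e_o\xi_{x_2}\rangle=\langle\check v,\pi(e_o)v\rangle
=\langle\check v,v\rangle.$$
Choose an antidominant $a\in A$ whose translation vector is within a fixed distance
of $-\nu/2$. Then $m_1$ and $a^{-1}m_2$ lie in a fixed compact set. So $\check v$
and $\pi(a)^{-1}v$ are fixed by a compact open subgroup $J$ which depends only on
$r$. If $c$ is large enough, $|\alpha(a)|<\varepsilon_J$ for the simple roots
outside $M$. Then (\ref{cass}) gives
$$\langle\check v,v\rangle=\langle j_{Q^-}\check v,j_Qv\rangle_Q.$$

It remains to identify the two vectors on the right. By symmetry it is enough to
treat $j_{Q^-}\check v$. We argue as in [CD], Section 3.1. Take $b\in A_M$ strictly
$Q$-antidominant with $\theta_1(b)=b^{-1}$. Then $m_1$ is the midpoint of
$[b^nm_1,\theta_1(b^nm_1)]$. By Lemma \ref{key1},
$$\langle\xi_{x_1},\pi(b^n)w\rangle=\langle\check v,\pi(b^n)w\rangle,\qquad
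w\in V^{K_{m_1}}.$$
Take $n$ large and apply (\ref{lag}) and (\ref{cass}). It follows that
$(\xi_{x_1})_{Q^-}$ and $j_{Q^-}\check v$ agree on $j_Q(\pi(b^n)V^{K_{m_1}})$. By
Jacquet's lemma, this is the space of all $(K_{m_1}\cap M)$-fixed vectors of $V_Q$.
Since $j_{Q^-}\check v$ is fixed by $K_{m_1}\cap M$, it is the average of
$(\xi_{x_1})_{Q^-}$ under this group. This proves (i).

In the situation of (ii), $Q$ is proper. So (\ref{value}) vanishes for all the
minimal cells of the stratum, and $T$ vanishes on that stratum.
\end{proof}

\section{Appendix}

\subsection{Residual characteristic 2}\label{dyadic}
We finish the proof of Proposition \ref{r0} (ii). Here $p=2$, so $\F$ has
characteristic zero. Let $\mathcal O$ be its ring of integers and let $e$ be the
valuation of $2$.

Adding to a faithful representation its twist by $\si$, we embed $G$ in $GL(n,\F)$
in such a way that $\si$ is the conjugation by a matrix. Then so is every
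$\theta_x$. Put $\Gamma_m=G\cap(1+\varpi^mM_n(\mathcal O))$. On each factor of the
product decomposition of Section 2.2, the Moy--Prasad filtration and the congruence
filtration differ by a bounded shift. Hence there is an integer $c_0$ such that
$$\Gamma_{m+c_0}\subset G_{y,m}\subset\Gamma_{m-c_0},\qquad y\in D,\ m\ \text{large}.$$

The assertion to be proved is invariant under simultaneous conjugation of $y$,
$\theta$, $a$ and $b$. So we may assume that $y\in D$. Let $m$ be the integer part
of $r$. Then $a,b\in\Gamma_{m-c_0}$, hence $c\in\Gamma_{2m-2c_0}$. For $m$ large,
$$k=\sum_{j\geq0}\binom{1/2}{j}(c-1)^j=\exp\big(\tfrac12\log c\big)$$
converges, and $k^2=c$. The second expression shows that $k\in G$, and the first
shows that $k\in\Gamma_{2m-2c_0-2e}$. For $m$ large this group is contained in
$\Gamma_{m+1+c_0}\subset G_{y,r+}$. Finally $\theta(k)$ is the value of the same
series at $\theta(c)=c^{-1}$, which is $k^{-1}$. \qed

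\subsection{A spherical space without Howe's property}\label{triple}
Let $S=SL(2,\F)$ and $G=S^3$, and let $H$ be the diagonal subgroup. The space
$X=H\bb G$ is spherical with reductive stabilizer, and it is wavefront in the sense
of [SV]. We identify it with $S\times S$ by
$(g_1,g_2,g_3)\mapsto(g_3^{-1}g_1,g_3^{-1}g_2)$. Then $H$ acts by simultaneous
conjugation. Put $K_0=SL(2,\mathcal O)$, $K=K_0^3$ and $\Omega=K_0\times K_0$.

\begin{prop}
The $H$-invariant measures on the closed $H$-orbits which meet $\Omega$ have an
infinite dimensional space of restrictions to $C_c^\infty(X)^K$.
\end{prop}
\begin{proof}
Let $o$ be the vertex of the tree of $S$ which is fixed by $K_0$. We give the edges
length $1$. For $n$ even, let $f_n$ be the characteristic function of the set of
$(g,h)$ such that $d(o,go)=2n$ and $ho=o$. It belongs to $C_c^\infty(X)^K$.

Choose $g\in K_0$ whose characteristic polynomial is irreducible modulo $\varpi$.
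Then $o$ is its only fixed vertex, so $d(y,gy)=2d(y,o)$ for every vertex $y$. Put
$$h_j=\begin{pmatrix}1&1\\ \varpi^{2j+1}&1+\varpi^{2j+1}\end{pmatrix},\qquad
T_j(f)=\int_Sf(s^{-1}gs,s^{-1}h_js)\,ds,$$
with $\mathrm{vol}(K_0)=1$. The map $s\mapsto s^{-1}gs$ is proper. So $T_j$ is an
invariant measure on a closed orbit, and this orbit meets $\Omega$. The $S$-orbit
of $o$ consists of the vertices at even distance from $o$. Hence
$$T_j(f_n)=\#\{y\mid d(o,y)=n,\ h_jy=y\}.$$

For $j$ large, the discriminant $\varpi^{2j+1}(4+\varpi^{2j+1})$ of $h_j$ has odd
valuation. So $h_j$ is regular elliptic and fixes finitely many vertices. Thus
$T_j(f_n)=0$ for all but finitely many $n$. On the other hand, $h_j$ tends to a
unipotent element of $K_0$, which fixes a ray starting at $o$. So for each even $n$
one has $T_j(f_n)\neq0$ when $j$ is large. The sequences $(T_j(f_n))_n$ have finite
but unbounded supports. Therefore they span an infinite dimensional space.
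\end{proof}

\section{References}

\noindent[BM] Barbasch D., Moy A., A new proof of the Howe conjecture. J. Amer.
Math. Soc. 13 (2000), 639--650.

\noindent[BKV] Bezrukavnikov R., Kazhdan D., Varshavsky Y., On the depth $r$
Bernstein projector. Selecta Math. 22 (2016), 2271--2311.

\noindent[BH] Bridson M., Haefliger A., Metric spaces of non-positive curvature.
Grundlehren Math. Wiss. 319, Springer, 1999.

\noindent[CD] Carmona J., Delorme P., Constant term of Eisenstein integrals on a
reductive $p$-adic symmetric space. Trans. Amer. Math. Soc. 366 (2014), 5323--5377.

\noindent[Cl] Clozel L., Orbital integrals on $p$-adic groups: a proof of the Howe
conjecture. Ann. of Math. 129 (1989), 237--251.

\noindent[DB] DeBacker S., Homogeneity results for invariant distributions of a
reductive $p$-adic group. Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 391--422.

\noindent[EM] Eskin A., McMullen C., Mixing, counting, and equidistribution in Lie
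groups. Duke Math. J. 71 (1993), 181--209.

\noindent[Ha] Hakim J., Admissible distributions on $p$-adic symmetric spaces.
J. Reine Angew. Math. 455 (1994), 1--19.

\noindent[HC] Harish-Chandra, Admissible invariant distributions on reductive
$p$-adic groups. Notes by S. DeBacker and P. Sally. Univ. Lecture Ser. 16, Amer.
Math. Soc., 1999.

\noindent[He] He X., Cocenters of $p$-adic groups, I: Newton decomposition. Forum
Math. Pi 6 (2018), e2.

\noindent[HN] He X., Nie S., Minimal length elements of extended affine Weyl groups.
Compos. Math. 150 (2014), 1903--1927.

\noindent[Ho] Howe R., Two conjectures about reductive $p$-adic groups. Proc.
Sympos. Pure Math. 26 (1973), 377--380.

\noindent[KP] Kaletha T., Prasad G., Bruhat--Tits theory: a new approach. New Math.
Monogr. 44, Cambridge Univ. Press, 2023.

\noindent[KT] Kato S., Takano K., Subrepresentation theorem for $p$-adic symmetric
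spaces. Int. Math. Res. Not. 2008, no. 11.

\noindent[L] Lagier N., Terme constant de fonctions sur un espace sym\'etrique
r\'eductif $p$-adique. J. Funct. Anal. 254 (2008), 1088--1145.

\noindent[Li] Li H., A local trace formula for $p$-adic infinitesimal symmetric
spaces: the case of Guo--Jacquet. arXiv:2105.00087.

\noindent[MS] Meyer R., Solleveld M., Characters and growth of admissible
representations of reductive $p$-adic groups. J. Inst. Math. Jussieu 11 (2012),
289--331.

\noindent[MP] Moy A., Prasad G., Jacquet functors and unrefined minimal $K$-types.
Comment. Math. Helv. 71 (1996), 98--121.

\noindent[RR] Rader C., Rallis S., Spherical characters on $p$-adic symmetric
spaces. Amer. J. Math. 118 (1996), 91--178.

\noindent[Ri] Richardson R. W., Orbits, invariants, and representations associated
to involutions of reductive groups. Invent. Math. 66 (1982), 287--312.

\noindent[SV] Sakellaridis Y., Venkatesh A., Periods and harmonic analysis on
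spherical varieties. Ast\'erisque 396 (2017).

\end{document}
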